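\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\pool}{\mathrm{pool}}
\newcommand{\energy}{\mathcal{E}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mS}{\mathbf{S}}
\newcommand{\mL}{\mathbf{L}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}

\title{Dynamic Electrical Flows in Minor-Free Graphs\\ in Polylogarithmic Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic fully dynamic algorithm that $(1+\eps)$-approximates the energy of the electrical flow (the effective resistance) between any two vertices of a $K_h$-minor-free graph. For $n$ vertices and integer weights up to $W$, its worst-case update and query times are $(h\log(nW/\eps))^{O(1)}$. Goranci, Henzinger and Peng obtained the first sublinear bounds for this problem, $\tilde O(n^{2/3}\eps^{-2})$ for planar graphs, and later improved them to $\tilde O(\sqrt n\,\eps^{-2})$. Both of their algorithms are randomized.

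We replace separators by much smaller vertex sets that intercept almost all random walks, and we show how to find these sets in the changing graph. The result is a hierarchy of vertex sparsifiers whose overhead does not multiply from one level to the next.
\end{abstract}

\section{Introduction}
A fully dynamic graph algorithm answers queries about a graph while edges are inserted and deleted. For planar and minor-free graphs, a standard approach is to cut the graph along separators and to compress each piece onto its boundary. Goranci, Henzinger and Peng~\cite{GHP17} cast this approach in terms of \emph{vertex sparsifiers} and used it to maintain electrical flows in sublinear time. Since separators may need $\Omega(\sqrt n)$ vertices, an algorithm that recomputes the sparsifiers of whole pieces does not go below $\sqrt n$ time per operation.

In this paper, we show that electrical flows in minor-free graphs can be maintained in polylogarithmic time, deterministically and to inverse-polynomial accuracy.

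\subsection{Our Results}
Let $G$ be a simple undirected graph on a fixed set $V$ of $n$ vertices, whose edge weights are conductances. Let $\energy_G(s,t)$ be the energy of the unit $s-t$ electrical flow, which is $\infty$ if $s$ and $t$ are disconnected. The \emph{all-pairs electrical flow} problem asks for the following operations.
\begin{itemize}
\item \textsc{Insert}$(u,v,w)$: add the edge $(u,v)$ with weight $w$. The graph is promised to remain $K_h$-minor-free.
\item \textsc{Delete}$(u,v)$: remove the edge $(u,v)$.
\item \textsc{ElectricalFlow}$(s,t)$: return a value between $\energy_G(s,t)$ and $(1+\eps)\energy_G(s,t)$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$, and let $G$ be a dynamic $n$-vertex $K_h$-minor-free graph with weights in $\{1,\dots,W\}$. There is a deterministic data structure for the all-pairs electrical flow problem with worst-case update and query time
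\[(h\log(nW/\eps))^{O(1)}.\]
Its preprocessing time and space are $n\,(h\log(nW/\eps))^{O(1)}$. The exponents are absolute constants, and the bounds count bit operations.
\end{theorem}

The table compares the worst-case times per operation for fixed $h$ and polynomially bounded weights. Here $\xi>0$ is any constant.
\begin{center}
\begin{tabular}{llll}
 & planar & minor-free & \\ \hline
\cite[Theorem 1.1]{GHP17} & $\tilde O(n^{2/3}\eps^{-2})$ & $\tilde O(n^{2/3+\xi}\eps^{-2})$ & randomized\\
\cite{GHP18} & $\tilde O(n^{1/2}\eps^{-2})$ & $\tilde O(n^{1/2}\eps^{-2}+n^{1/2+\xi})$ & randomized\\
Theorem~\ref{thm:main} & $\log^{O(1)}(n/\eps)$ & $\log^{O(1)}(n/\eps)$ & deterministic
\end{tabular}
\end{center}
The algorithm needs no embedding and no degree bound. It uses more than the existence of small separators, and this appears necessary: on $\sqrt n$-separable graphs, exact or sufficiently accurate effective resistances require polynomial time per operation under the OMv conjecture~\cite{GHP18}.

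\paragraph{Remark.} Real weights in $[1,W]$ are handled by scaling and rounding. Our bounds depend on $\log W$, whereas the theorem of~\cite{GHP17} is stated without a bound on the weights. Our exponent is large, and we make no attempt to optimize it.

\subsection{Our Techniques}
We keep entrywise approximations of the Schur complements onto nested sets $V=N_0\supseteq N_1\supseteq\cdots$. To update a batch of edges, we add their endpoints to all of these sets, change the edges, and eliminate the endpoints again in new levels. The danger is that the matrices become denser by a polylogarithmic factor with every level. Two ideas prevent this.

The first is \emph{screening}. For every vertex set $B$ in a minor-free graph, there is a much smaller set $X$ such that a random walk stopped at $X$ has a non-negligible chance to reach only polylogarithmically many vertices of $B$. Adding $X$ to the terminals restores sparsity. The size of $X$ and the resulting sparsity are bounded using $G$ itself, so they do not depend on the earlier levels.

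The vertices of $X$ may have been eliminated long ago, and we have no time to search for them. The second idea is to give each eliminated vertex a \emph{representative} at a higher level that intercepts walks almost as well. This relation is certified by a few \emph{witnesses}, and it remains valid until a terminal or an update comes close to one of them. Each terminal then has a small pool of candidates, and a greedy covering algorithm finds a screening set in these pools.

\subsection{Related Work}
For general graphs, Durfee et al.~\cite{DGGP19} obtained sublinear update and query times, and Chen et al.~\cite{CGHPS20} obtained $n^{2/3+o(1)}\eps^{-O(1)}$ amortized time with a hierarchy of Schur complements. Goranci et al.~\cite{GKPZZ26} recently achieved subpolynomial amortized time for insertions only and $\eps\ge1/\log^{O(1)}n$. Like us, they repair batches of terminals by adding auxiliary ones, although the quantity they control is a sum of leverage scores. Filtser et al.~\cite{FGMPP26} maintain approximate minimum $s-t$ cuts of planar graphs in subpolynomial time.

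For elliptic operators on Euclidean domains, the screening effect is known to yield sparse Cholesky factors~\cite{SSO21}, and Minden et al.~\cite{MDHY16} update hierarchical factorizations after local changes. Our proof of screening adapts the random elimination argument of Schild, Rao and Srivastava~\cite{SRS18} and combines it with a crossing argument for random paths in the style of Biswal, Lee and Rao~\cite{BLR10}. We also use the truncated random walks of Spielman and Teng~\cite{ST13} and background rebuilding as in Overmars and van Leeuwen~\cite{OvL81}.

\section{Preliminaries}
\paragraph{Basic Definitions.}
Let $\mL$ be the Laplacian of $G$ and let $\chi_{s,t}=\mathbf 1_s-\mathbf 1_t$. If $s$ and $t$ are connected, then $\energy_G(s,t)=\chi_{s,t}^T\mL^\dagger\chi_{s,t}$. We work with
\[\mM=\mI+\omega\mL,\qquad \omega=\lceil 8n^2/\eps\rceil,\]
and write $w_{ab}=-\mM(a,b)\ge1$ for each edge $ab$. Fix an integer $\Gamma=\Theta(n^3W/\eps)$ that exceeds both $1+\omega nW$ and a large absolute constant. Then $\mI\preceq\mM\preceq\Gamma\mI$. We may assume $4\le h\le\Gamma$. Put $\lambda=\lceil\log_2\Gamma\rceil$, and let $\poly$ stand for $(h\lambda)^{O(1)}$. We write $X+x$ for $X\cup\{x\}$. Inequalities between vectors, and all approximation errors, are entrywise.

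\paragraph{Schur Complements and Walks.}
Let $X\subseteq V$. We use the following notation.
\begin{itemize}
\item $\mS_X$ is the Schur complement of $\mM$ onto $X$.
\item The \emph{weight} of a walk is the product of $w_{ab}$ over its steps, divided by $\mM(x,x)$ for each interior visit to a vertex $x$. For $u\ne v$, $c_X(u,v)$ is the total weight of the $u-v$ walks with no interior vertex in $X\cup\{u,v\}$. Those that have $x$ as an interior vertex weigh $c_X(u,v\mid x):=c_X(u,v)-c_{X+x}(u,v)$.
\item $g_X$ is the inverse of $\mM[V\setminus X,V\setminus X]$, padded with zeros. Its entries sum the walks that avoid $X$, where we now divide by $\mM(x,x)$ for every visit, including the ends.
\item $\pi_X(x,u)$ is the probability that the random walk from $x$ first meets $X$ at $u$. This walk moves from $a$ to $b$ with probability $w_{ab}/\mM(a,a)$ and dies with the remaining probability.
\item For $x,y\notin X$, the \emph{profile} of $x$ and the \emph{correlation} of $x$ and $y$ are
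\[z_x=\frac{\pi_X(x,\cdot)}{\sqrt{g_X(x,x)}}\in\mathbb R^X,\qquad \rho(x,y)=\frac{g_X(x,y)}{\sqrt{g_X(x,x)g_X(y,y)}}.\]
\end{itemize}
The next statements are standard. They follow from block elimination, or by cutting walks at a first or last visit.

\begin{fact}\label{fact}
Let $x\notin X$.
\begin{enumerate}
\item $\mS_X$ is diagonally dominant, has off-diagonal entries $-c_X(u,v)$, and satisfies $\mI\preceq\mS_X\preceq\Gamma\mI$. For $T\subseteq X$, the values of $c_T,g_T,\pi_T$ on $X$ do not change if $\mM$ is replaced by $\mS_X$.
\item $1/\Gamma\le g_X(x,x)\le1$ and $0\le g_X(y,x)\le g_X(x,x)$. Both $c_X$ and $g_X$ decrease as $X$ grows, and $g_X(u,v)-g_{X+x}(u,v)=g_X(u,x)g_X(x,v)/g_X(x,x)$.
\item If $x\in Z\subseteq V\setminus X$ and $u\in X$, then $\pi_X(x,u)=\sum_{y\in Z}g_X(x,y)c_{X\cup Z}(y,u)$. In particular, $\pi_X(x,u)=g_X(x,x)c_X(x,u)$.
\item $\mS_{X+x}[X,X]=\mS_X+z_xz_x^T$. Hence $c_X(u,v\mid x)=z_x(u)z_x(v)$ for distinct $u,v\in X$.
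\end{enumerate}
\end{fact}

\paragraph{Bridges.}
A \emph{bridge} is a pair $u,v$ of one of two kinds. Either $u,v\in X$ are distinct, and we put $f=\pi_X(\cdot,u)$, $f'=\pi_X(\cdot,v)$, $\kappa=c_X(u,v)$. Or $u,v\notin X$, and we put $f=g_X(\cdot,u)$, $f'=g_X(\cdot,v)$, $\kappa=g_X(u,v)$. Draw one of the walks summed in $\kappa$, with probability proportional to its contribution. It visits $x\notin X$ with probability
\[p_{uv}(x)=\frac{f(x)f'(x)}{\kappa\,g_X(x,x)}.\]
For $x,y\notin X$ we have $f(y)\ge f(x)g_X(y,x)/g_X(x,x)$, and likewise for $f'$. Therefore
\begin{equation}\label{eq:corr}
p_{uv}(y)\ge\rho(x,y)^2p_{uv}(x),\qquad z_y\ge\rho(x,y)z_x,\qquad \rho(y,y')\ge\rho(y,x)\rho(x,y').
\end{equation}
Since $\mM f\ge0$ outside $X$, we have $f(a)\ge f(b)/\Gamma$ whenever $a\notin X$ is adjacent to $b$. For $u\ne v$, computing divergences shows that
\begin{equation}\label{eq:flow}
J(a,b)=w_{ab}\bigl(f(a)f'(b)-f(b)f'(a)\bigr)/\kappa
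\end{equation}
is a unit flow from $u$ to $v$.

\paragraph{Separators.}
The following theorem is due to Lee~\cite{Lee17}. It also follows from Theorem~1.1 of Korhonen and Lokshtanov~\cite{KL24}, since these graphs exclude the subdivided $K_h$ as an induced minor.

\begin{theorem}[\cite{Lee17,KL24}]\label{thm:sep}
Let $H$ be the intersection graph of a family of connected vertex sets in a $K_h$-minor-free graph. Then one can delete $h^{O(1)}\sqrt{|E(H)|}$ vertices from $H$ so that every component has at most $\max\{1,2|V(H)|/3\}$ vertices.
\end{theorem}

\section{Screening in Minor-Free Graphs}
\subsection{Existence of Screening Sets}
We first show that vertices which a bridge often visits tend to be correlated.

\begin{lemma}\label{lem:corr}
Consider a bridge with $\kappa\ge2^{-\lambda^{12}}$, and let $\eta\ge2^{-\lambda^{12}}$. Every probability distribution on $\{x:p_{uv}(x)\ge\eta\}$ gives mass $\Omega(\eta^2/\lambda^{12})$ to a set whose pairwise correlations are at least $\eta^4/36$.
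\end{lemma}
\begin{proof}
On the support, $f$ and $f'$ lie in $[\eta\kappa/\Gamma,1]$. Condition on a set of mass $\Omega(\lambda^{-12})$ on which $f/f'$ varies by a factor of at most $2$. The bridge visits two given vertices $x,y$ of this set with probability at most
\[\frac{\bigl(f(x)f'(y)+f(y)f'(x)\bigr)g_X(x,y)}{\kappa\,g_X(x,x)g_X(y,y)}\le3\rho(x,y)\sqrt{p_{uv}(x)p_{uv}(y)}\le3\rho(x,y).\]
For independent random $x,y$, this probability has mean at least $\eta^2$ by Jensen's inequality. So some $y$ has $\mathbb E_x\rho(x,y)\ge\eta^2/3$, and the vertices $x$ with $\rho(x,y)\ge\eta^2/6$ have mass at least $\eta^2/6$. Now apply~\eqref{eq:corr}.
\end{proof}

The next lemma is the main use of the excluded minor. It finds one vertex that lies on many bridges.

\begin{lemma}\label{lem:hub}
Let $U\subseteq V\setminus X$ be nonempty, with $g_X(u,v)\ge2^{-\lambda^{12}}$ for all $u,v\in U$. Then some $y\notin X$ satisfies $\sum_{u,v\in U}p_{uv}(y)\ge|U|^2/\poly$.
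\end{lemma}
\begin{proof}
Restrict $\mM$ to the component of $G-X$ that contains $U$. Replace each edge of weight $w$ by a path of $\Gamma$ edges of weight $\Gamma w$. Keep the row sums of the old vertices and give the new ones row sum zero. The resulting matrix $\mM'$ has $n'\le\Gamma^3$ rows, and its inverse $g$ agrees with $g_X$ on the old vertices. For $u\in U$, the function $g(\cdot,u)$ is linear on each new path, and its values at the two ends differ by a factor of at most $\Gamma$. Hence it changes by a factor of at most $2$ along each new edge.

\emph{A random path for each pair.} Fix $u,v\in U$, extend $f,f',J$ to the subdivided graph, and put
\[\varphi=\sqrt{ff'/\kappa},\qquad\vartheta=\tfrac12\ln(f'/f).\]
Cauchy--Schwarz gives $\mM'\varphi\ge0$. So $\hat\mM=\mathrm{diag}(\varphi)\mM'\mathrm{diag}(\varphi)$ is diagonally dominant, with edge weights $\hat w_{ab}=w_{ab}\varphi(a)\varphi(b)$. Write $\nabla_e$ for the difference along $e$, and orient the edges so that $\nabla_e\vartheta\ge0$. Then $J_e=2\hat w_e\sinh\nabla_e\vartheta\le3\hat w_e\nabla_e\vartheta$, because $\nabla_e\vartheta\le\ln2$. Hence
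\begin{equation}\label{eq:energy}
\sum_eJ_e^2/\hat w_e\le3\sum_eJ_e\nabla_e\vartheta=3(\vartheta(v)-\vartheta(u))\le3\lambda^{12}.
\end{equation}
The flow $J$ is acyclic, so there is a random $u-v$ path $P_{uv}$ that uses each $e$ with probability $J_e$. For $u=v$ we have $J=0$ and take the trivial path.

\emph{A random elimination order.} This step follows~\cite{SRS18}. Order the $n'$ vertices uniformly at random. Let $Y_y$ consist of $y$ and its predecessors, let $\phi_y=\pi_{Y_y}(\cdot,y)$, and let $\psi_y=\phi_y/(\phi_y^T\mM'\phi_y)^{1/2}\ge0$. The vector $\mM'\phi_y$ is supported on $Y_y$, where all later $\phi_{y'}$ vanish. So the $\psi_y$ are $\mM'$-orthonormal, and $g=\sum_y\psi_y\psi_y^T$.

The function $\hat\phi_y=\varphi(y)\phi_y/\varphi$ is the corresponding hitting probability for $\hat\mM$. With $d_y=\hat\phi_y^T\hat\mM\hat\phi_y$ we have $\psi_y/\varphi=\hat\phi_y/\sqrt{d_y}$. Given the set of the first $i$ vertices, the $i$-th is uniform in it, so $\mathbb E\sum_y\hat\phi_y(a)\le\sum_{i\le n'}1/i=O(\lambda)$ for each $a$. For $e=ab$ put $\mu_y(e)=1/n'+\hat\phi_y(a)+\hat\phi_y(b)$, so that $\mathbb E\sum_y\mu_y(e)=O(\lambda)$. Then
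\[\sum_e\frac{\hat w_e(\nabla_e\hat\phi_y)^2}{\mu_y(e)}\le\ln(1+n'\hat\phi_y)^T\,\hat\mM\hat\phi_y=d_y\ln(1+n').\]
The equality holds because $\hat\mM\hat\phi_y$ is supported on $Y_y$, where $\hat\phi_y$ is the indicator of $y$. Define $A_{uv}(y)=\mathbb E_{P_{uv}}\max_{x\in P_{uv}}\psi_y(x)/\varphi(x)$. By Cauchy--Schwarz,
\[A_{uv}(y)\le\frac{\psi_y(u)}{\varphi(u)}+\sum_e\frac{J_e|\nabla_e\hat\phi_y|}{\sqrt{d_y}}\le\frac{\psi_y(u)}{\varphi(u)}+\Bigl(\ln(1+n')\sum_e\mu_y(e)\frac{J_e^2}{\hat w_e}\Bigr)^{1/2}.\]
Since $\varphi(u)^2=g(u,u)=\sum_y\psi_y(u)^2$, inequality~\eqref{eq:energy} gives $\mathbb E\sum_yA_{uv}(y)^2\le C$ for some $C=O(\lambda^{14})$.

Now let $u,v,u',v'$ be independent and uniform in $U$, and draw $P_{uv}$ and $P_{u'v'}$ independently. If the paths meet, let $x$ be a common old vertex. The functions $\psi_y$ do not depend on the pair, and
\[\sum_y\frac{\psi_y(x)}{\varphi_{uv}(x)}\cdot\frac{\psi_y(x)}{\varphi_{u'v'}(x)}=\bigl(p_{uv}(x)p_{u'v'}(x)\bigr)^{-1/2}.\]
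Consequently
\begin{equation}\label{eq:meet}
\mathbb E\Bigl[\mathbf 1_{\text{the paths meet}}\cdot\bigl(p_{uv}(x)p_{u'v'}(x)\bigr)^{-1/2}\Bigr]\le\mathbb E\sum_yA_{uv}(y)A_{u'v'}(y)\le C.
\end{equation}

\emph{The paths often meet.} Choose independent uniform vertices $u_i$ and $v_{ij}=v_{ji}$ of $U$, for distinct $i,j\le h$. Draw a path $P_{i,j}$ from $u_i$ to $v_{ij}$ as above, and view it in $G$. Suppose that $P_{i,j}$ and $P_{k,l}$ are disjoint whenever $i\ne k$ and $\{i,j\}\ne\{k,l\}$. For $i<j$, cut $P_{i,j}$ just before it first meets $P_{j,i}$. The remainder contains $u_i$, because $u_i$ lies on other paths $P_{i,k}$. The sets $\bigcup_jP_{i,j}$ are now connected, disjoint and pairwise adjacent, so they form a $K_h$ minor. Hence one of these at most $h^4$ pairs always meets. Each pair is distributed as $(P_{uv},P_{u'v'})$, so these two paths meet with probability at least $h^{-4}$.

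By~\eqref{eq:meet} and Markov's inequality, with probability at least $h^{-4}/2$ there is an $x$ with $p_{uv}(x),p_{u'v'}(x)\ge\eta:=(2Ch^4)^{-2}$. Fix $u,v$ such that this holds for an $h^{-4}/2$ fraction of the pairs $u',v'$, and apply Lemma~\ref{lem:corr} to the resulting distribution of $x$. By~\eqref{eq:corr}, any $y$ in the correlated set has $p_{u'v'}(y)\ge1/\poly$ for a $1/\poly$ fraction of all pairs.
\end{proof}

Set $\delta_0=2^{-\lambda^9}$. Repeated use of Lemma~\ref{lem:hub} gives screening sets.

\begin{lemma}[Screening]\label{lem:screen}
There is a number $\gamma=\poly$ with the following property. For all $B\subseteq V$ and $D\ge\gamma$, there is a set $X$ with $|X|\le\gamma|B|/D$ such that every $a\notin X$ has $c_X(a,u)\ge\delta_0$ for at most $D$ vertices $u\in B$ and for at most $\gamma$ vertices $u\in X$.
\end{lemma}
\begin{proof}
Let $\ell=\lambda^{10}$ and $d\ge4$. We first construct a set $X=X(B,d)$ of size at most $\gamma_0|B|/d$, with $2\le\gamma_0=\poly$, such that each $a$ has $g_X(a,u)\ge2^{-\ell}$ for at most $d$ vertices $u\in B$. Start with $X=\emptyset$ and put
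\[k(u,v)=g_X(u,v)^{1/\ell},\qquad\Phi=\sum_{u,v\in B}k(u,v),\qquad\mu=\max_{a\in V}\sum_{u\in B}k(a,u)\ge\Phi/|B|.\]
We are done once $\mu\le d/2$. Otherwise take the maximizing $a$. By dyadic grouping there is an $s\ge1/(2n)$ such that $U=\{u\in B:k(a,u)\ge s\}$ has $s|U|=\Omega(\mu/\lambda)$. Fact~\ref{fact}(2) gives $k(u,v)\ge k(u,a)k(a,v)\ge s^2$ on $U$, so Lemma~\ref{lem:hub} applies. Adding its vertex $y$ to $X$ multiplies $k(u,v)$ by $(1-p_{uv}(y))^{1/\ell}\le1-p_{uv}(y)/\ell$. So $\Phi$ drops by at least $\mu^2/\poly$. As $\mu$ never increases and $\Phi\le\mu|B|$, at most $\poly\cdot|B|/2^i$ steps have $\mu\in[2^i,2^{i+1})$. Summing over $i$ gives the size bound.

Now let $\gamma=4\lambda\gamma_0$, $X_1=X(B,D/2)$, $X_{i+1}=X(X_i,2\gamma_0)$ and $X=\bigcup_iX_i$. The sizes halve, so $|X|\le4\gamma_0|B|/D$. Suppose $a\notin X$ and $c_X(a,u)\ge\delta_0$. Then $g_{X_i}(a,u)\ge\delta_0/\Gamma^2\ge2^{-\ell}$ whenever $u\notin X_i$. So at most $D/2$ such $u$ lie in $B\setminus X_1$, and at most $2\gamma_0$ lie in each $X_i\setminus X_{i+1}$. The latter add up to at most $\gamma/2$.
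\end{proof}

\subsection{Replacing One Vertex by Another}
The next lemma gives two conditions under which $y$ intercepts walks almost as well as $x$. In this subsection, profiles are taken with respect to $X$.

\begin{lemma}\label{lem:replace}
Let $T\subseteq X$, $x\notin X$ and $\eta,\theta\in(0,1)$. Suppose that $z=z_x$ has at most $d$ entries above $\theta$, where $d\ge1$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $y\notin X$ and $z_y\ge(1-\eta)z-\theta$;
\item[(b)] $y\in X$, $z(y)\ge\max z-\theta$, and $z(a)z(b)\le\eta\,c_X(a,b)+\theta$ for all distinct $a,b\in X$.
\end{enumerate}
Then for all distinct $u,v\in T$,
\[c_T(u,v\mid y)\ge c_T(u,v\mid x)-4\eta d^2c_T(u,v)-\Gamma^{O(1)}\theta.\]
\end{lemma}
\begin{proof}
Let $f,f'$ be the restrictions of $\pi_T(\cdot,u),\pi_T(\cdot,v)$ to $X$. By the Sherman--Morrison formula, adding $\zeta\zeta^T$ to $\mS_X$ raises the $(u,v)$ entry of its Schur complement onto $T$ by
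\[\Phi(\zeta)=\frac{(\zeta^Tf)(\zeta^Tf')}{1+\zeta^Tg_T\zeta}.\]
By Fact~\ref{fact}(4), $c_T(u,v\mid x)=\Phi(z)$. Note that all profile entries lie in $[0,\sqrt\Gamma]$.

(a) Let $\zeta=((1-\eta)z-\theta)_+\le z_y$. The matrices $\mS_X+\zeta\zeta^T\le\mS_X+z_yz_y^T$ are positive definite with nonpositive off-diagonal entries. Every walk therefore weighs at least as much in the first as in the second, and so $\Phi(z_y)\ge\Phi(\zeta)$. On $[0,\sqrt\Gamma]^X$ the function $\Phi$ is $\Gamma^{O(1)}$-Lipschitz, and $\Phi((1-\eta)z)\ge(1-2\eta)\Phi(z)$. The claim follows.

(b) Let $T'=T+y$, $c=c_{T'}(u,v)$, and now define $f,f'$ with respect to $T'$. Then
\[c_T(u,v\mid x)-c_T(u,v\mid y)\le c_{T'}(u,v\mid x)\le\sum_{a,b\in X}z(a)z(b)f(a)f'(b).\]
We claim that
\begin{equation}\label{eq:step}
f(a)f'(b)\le c\,\bigl(g_{T'}(a,a)+1/c_X(a,b)\bigr),
\end{equation}
where the last term is omitted if $a=b$. For $a=b$, either $a\in T'$ and both sides vanish, or this says $p_{uv}(a)\le1$. For $a\ne b$, expand $f(a)$ into walks from $u$ to $a$ in the graph of $\mS_X$. Let $f_0$ be the contribution of those that never take the step $a\to b$. Cutting at the first such step gives $f(a)=f_0(1+c_X(a,b)g_{T'}(b,a))$ and $f_0\,c_X(a,b)f'(b)\le c$. This proves~\eqref{eq:step}.

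The terms with $z(a)z(b)<4\Gamma\theta$ contribute $\Gamma^{O(1)}\theta$ in total. There are at most $d^2$ other terms. For each of them, the hypothesis gives $z(a)z(b)\le2\eta c_X(a,b)$ if $a\ne b$, and $z(a)z(b)\le2\eta c_X(a,y)$ if $a\ne y$. Also $g_{T'}(y,y)=0$, and $g_{T'}(a,a)\le1/c_X(a,y)$ for $a\ne y$ by Rayleigh monotonicity. By~\eqref{eq:step}, each such term is at most $4\eta c$.
\end{proof}

The two conditions complement each other: if many vertices violate the inequality in (b) for the same pair, then two of them satisfy (a).

\begin{lemma}\label{lem:pack}
Let $a,b\in X$ be distinct, let $c_X(a,b)\ge2^{-\lambda^{12}}$, and let $2^{-\lambda^{12}}\le\eta\le1$. Let $Z\subseteq V\setminus X$. Suppose that each $x\in Z$ has $z_x(a)z_x(b)\ge\eta c_X(a,b)$, and that $z_x$ has at most $d$ entries above $\theta$. If $|Z|\ge m(d,\eta)$, for a suitable integer $m(d,\eta)=(\lambda d/\eta)^{O(1)}$, then two distinct $x,y\in Z$ satisfy
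\[|z_x-z_y|\le\eta\min(z_x,z_y)+36\theta/\eta^4.\]
\end{lemma}
\begin{proof}
Put $\sigma=\eta^4/36$. By Lemma~\ref{lem:corr} and the pigeonhole principle, we may shrink $Z$ by a factor $(\lambda/\eta)^{O(1)}$ so that all correlations in $Z$ are at least $\sigma$ and all $g_X(x,x)$ lie in one interval $[s,(1+\eta/4)s]$. Let $Y$ be the set of at most $d$ coordinates in which one fixed member of $Z$ exceeds $\theta$. By~\eqref{eq:corr}, all profiles in $Z$ are at most $\theta/\sigma$ outside $Y$. So we may assume $Y\ne\emptyset$.

For $u\in Y$ let $m_u=\max_{x\in Z}\pi_X(x,u)$. By Fact~\ref{fact}(3) there is a vector $\nu_u\ge0$ supported on $Z$ such that $\zeta_u=g_X\nu_u$ equals $\pi_X(\cdot,u)/m_u$ on $Z$. These values lie in $[\sigma/2,1]$ by~\eqref{eq:corr}. As $g_X\ge\sigma s$ on $Z\times Z$, we get
\[\zeta_u^T\mM\zeta_u=\nu_u^T\zeta_u\le\|\nu_u\|_1\le1/(\sigma s).\]
Consider the map $\zeta=(\zeta_u)_{u\in Y}:V\to\mathbb R^Y$ and let $\varrho=\eta\sigma/16$. If $\|\zeta(x)-\zeta(y)\|_2\le2\varrho$ for two members of $Z$, their profiles agree on $Y$ within a factor $(1+\eta/4)^{3/2}\le1+\eta$, and we are done.

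Otherwise the functions $b_x=(\varrho-\|\zeta(\cdot)-\zeta(x)\|_2)_+$, $x\in Z$, have disjoint supports. They are $1$-Lipschitz in $\zeta$ and vanish where $\zeta=0$, in particular on $X$. Hence $\sum_xb_x^T\mM b_x\le2\sum_u\zeta_u^T\mM\zeta_u\le2d/(\sigma s)$. On the other hand, $b_x^T\mM b_x\ge b_x(x)^2/g_X(x,x)\ge\varrho^2/(2s)$. So $|Z|\le4d/(\sigma\varrho^2)$, which is false if $m(d,\eta)$ is large enough.
\end{proof}

\section{Hierarchies of Approximate Schur Complements}
Let $\Lambda=2\lambda(\lambda+1)$. We write $O^*(\delta)$ for a quantity of absolute value at most $2^{O(\lambda^3)}\delta$. This absorbs factors $\Gamma^{O(\Lambda)}$ and $\poly$. We put $\delta^+=2^{\lambda^4}\delta$, so that $O^*(\delta)$ is negligible compared with $\delta^+/\poly$. All accuracies and thresholds used by the algorithm will lie in $[\delta_0,2^{-\lambda^8}]$. Numbers are stored with $\lambda^{10}$ fractional bits, so rounding errors are absorbed as well.

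All data is kept in balanced search trees with path copying. An operation thus produces a new version and leaves the old one intact, at logarithmic overhead.

\begin{definition}
A \emph{hierarchy} of accuracy $\delta$ and width $r$ consists of sets $V=N_0\supseteq\dots\supseteq N_k=N$, with $k\le\Lambda$, and the following data. Each \emph{level} $F_j=N_j\setminus N_{j+1}$ is partitioned into \emph{clusters} of size at most $r$. For each vertex $a$ of a cluster $Q\subseteq F_j$, we store row $a$ of $\mS_{N_j}$ with error at most $\delta$. The stored row has at most $r$ nonzero entries, all in $Q\cup N_{j+1}$. For the \emph{top} $N$, we store $\mS_N$ as a sparse matrix, with error at most $\delta$.
\end{definition}

All matrices that we invert approximate principal submatrices of some $\mS_X\succeq\mI$. Thus each matrix operation below multiplies errors by $\Gamma^{O(1)}$.

\subsection{Reading a Hierarchy}
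\begin{lemma}\label{lem:label}
Given $x$, we can compute sparse approximations of all vectors $\pi_{N_j}(x,\cdot)$, with error $O^*(\delta)$, in time $(r\lambda)^{O(1)}$. For $x,y\notin N$ and $u\in N$, the same bounds hold for $g_N(x,y)$, $z_x$, $c_N(x,\cdot)$ on $N$, and $c_N(x,u\mid y)$.
\end{lemma}
\begin{proof}
For $a\in F_i$ let $P(a,b)=\pi_{N_{i+1}}(a,b)$. These are the entries of $-\mS_{N_i}[F_i,F_i]^{-1}\mS_{N_i}[F_i,N_{i+1}]$. The stored rows of the cluster of $a$ give $P(a,\cdot)$ with error at most $\Gamma^C\delta$, for a large constant $C$, and with at most $r^2$ nonzero entries.

We claim that only $(r\lambda)^{O(1)}$ vertices $u$ have $\pi_{N_j}(x,u)>\Gamma^{\Lambda+C}\delta$. This probability is a sum of products of $P$ along at most $\Gamma^\Lambda$ sequences that ascend the levels from $x$ to $u$. So one sequence has product above $\Gamma^C\delta$, and each of its steps is one of the $r^2$ computed ones. Call a subsequence \emph{short} if its product is at least $\delta^{1/3}$. If short subsequences from $a\notin N_i$ end in distinct $b,b'\in F_i$, then $c_{N_i}(b,b')\ge\delta^{2/3}>\delta$ by Fact~\ref{fact}(4). Hence $b$ and $b'$ lie in one cluster. So short subsequences from a given vertex reach at most $\Lambda r+1$ vertices outside the top. Remove the last step of our sequence and split the rest greedily. We obtain at most three short subsequences joined by single steps. This proves the claim.

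Now start from $\mathbf 1_x$ and apply $P$ one level at a time. Inductively, the error at $N_j$ is at most $e_j=\Gamma^{\Lambda+C(j+1)}\delta$, and we then discard all entries that are at most $2e_j$. By the claim, few entries remain. Finally,
\[g_N(x,y)=\sum_{j<k}\ \sum_{a,b\in F_j}\pi_{N_j}(x,a)\,\mS_{N_j}[F_j,F_j]^{-1}(a,b)\,\pi_{N_j}(y,b),\]
and the other quantities follow from Fact~\ref{fact}(3) with $Z=\{x\}$ and $Z=\{x,y\}$.
\end{proof}

The \emph{label} $\lab(x)$ is the union of the supports of the computed vectors $\pi_{N_j}(x,\cdot)$. It contains $x$. For a set $A$, put $\lab(A)=\bigcup_{x\in A}\lab(x)$. By Fact~\ref{fact}(3),
\begin{equation}\label{eq:label}
c_{N_j}(a,u)=O^*(\delta)\qquad\text{if }u\notin N_j\text{ and }a\in N_j\setminus\lab(u).
\end{equation}

\subsection{Adding Terminals}
To \emph{promote} a set $A$ is to replace each $N_j$ by $N_j\cup A$ and each cluster $Q$ by $Q\setminus A$. We call $A$ \emph{$(d,\theta)$-tame} if, for each $j<k$ and $a\in F_j\setminus A$, at most $d$ vertices $u\in A\setminus N_j$ have $c_{N_j\cup A}(a,u)\ge\theta$. By monotonicity, a union of $s$ such sets is $(sd,\theta)$-tame.

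\begin{lemma}\label{lem:promote}
A $(d,\theta)$-tame set $A$, with $\theta\ge\delta$, can be promoted in time $|A|(rd\lambda)^{O(1)}$. The new hierarchy has accuracy $O^*(\theta)$ and width $r+d$.
\end{lemma}
\begin{proof}
Pad all matrices with zeros, and let $\Delta_j=\mS_{N_j\cup A}-\mS_{N_j}$. Call a cluster \emph{dirty} if it meets $\lab(A)$. For $a$ in any other cluster of level $j$, the entries of $\mS_{N_j\cup A}$ between $a$ and $A\setminus N_j$ are $O^*(\delta)$ by~\eqref{eq:label}. Eliminating $A\setminus N_j$ from this matrix gives $\mS_{N_j}$, so row $a$ of $\Delta_j$ is $O^*(\delta)$. We keep the stored row of $a$.

Let $E(\mS,Q)=\mS[\cdot,Q]\,\mS[Q,Q]^{-1}\mS[Q,\cdot]$. Entries between different clusters of a level are at most $\delta$ in absolute value, both before and after the promotion. Therefore $\Delta_0=0$ and
\[\Delta_{j+1}=\Delta_j+\sum_{Q\subseteq F_j\text{ dirty}}\bigl(E(\mS_{N_j},Q)-E(\mS_{N_j\cup A},Q\setminus A)\bigr)+O^*(\delta).\]
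We evaluate this recurrence from the bottom. For $a\in Q\setminus A$ with $Q$ dirty, add row $a$ of the computed $\Delta_j$ to the stored row. Keep only the previously stored positions and the $d$ entries of largest absolute value in $A\setminus N_j$. A discarded entry in $N_j$ has true absolute value at most $\delta$, by monotonicity. A discarded entry in $A\setminus N_j$ has true absolute value at most $\theta$ plus twice the current error, by tameness. The old and new rows then give $\Delta_{j+1}$. At the end, add the part of $\Delta_k$ on $N\cup A$ to the top matrix.

The error grows by a factor $\Gamma^{O(1)}$ per level. There are $|A|(r\lambda)^{O(1)}$ dirty clusters, and each contributes $(rd)^{O(1)}$ entries.
\end{proof}

\subsection{Adding a Level}
\begin{lemma}\label{lem:elim}
Let $\xi\in(0,1)$, and suppose that at most $d|N|$ pairs in the top have $c_N(a,b)\ge\delta$. We can append a level so that the new top $X$ has $|X|\le\xi|N|$ and the accuracy is $O^*(\delta)$. The new level has width $(hd\lambda/\xi)^{O(1)}$, independently of $r$. The time is $(hd\lambda/\xi)^{O(1)}$ per stored entry of the top matrix.
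\end{lemma}
\begin{proof}
Let $H$ be the graph on $N$ of the stored off-diagonal entries of absolute value at least $\Gamma^6\delta$. It suffices to find $X$ and small clusters partitioning $N\setminus X$, such that their vertices have small degree in $H$ and no edge of $H$ joins two clusters. We then drop the off-diagonal entries outside $H$ and eliminate each cluster separately.

\emph{A good partition exists.} For $a\in N$ let $R_a=\{x:\pi_N(x,a)\ge\sqrt{\Gamma\delta}\}$. By the maximum principle, $R_a$ is connected and contains $a$. Let $H'$ join $a$ and $b$ if $R_a$ and $R_b$ intersect or are adjacent. This is an intersection graph of connected sets in the subdivision of $G$, which is $K_h$-minor-free. Each edge $ab$ of $H'$ is an edge of $G$, or else some $x\notin N$ has $\pi_N(x,a)\pi_N(x,b)\ge\delta$. In both cases $c_N(a,b)\ge\delta$, so $H'$ has at most $d|N|$ edges.

Moreover $H\subseteq H'$. Indeed, for an edge $ab$ of $H$, the flow~\eqref{eq:flow} of the bridge $a,b$ crosses from $\{f>f'\}$ to $\{f\le f'\}$. So some edge $xy$ of this cut has $f(x)f'(y)\ge c_N(a,b)/\Gamma^3\ge\Gamma^2\delta$. We have $f(x)\ge f'(x)\ge f'(y)/\Gamma$ if $x\notin N$, and $f(x)=1$ otherwise. Hence $x\in R_a$, and symmetrically $y\in R_b$.

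Given $\alpha\in(0,1)$, delete the vertices of degree above $4d/\alpha$ from $H'$ and apply Theorem~\ref{thm:sep} recursively. This gives a set $X_0$ of at most $\alpha|N|$ vertices such that the components of $H-X_0$ have size at most $r_0=(hd/\alpha)^{O(1)}$.

\emph{Finding a partition.} We use truncated walks as in~\cite{ST13}. Put
\[\Delta=\lceil8d/\xi\rceil,\quad\tau=\lceil(4\Delta/\xi)^2\ln(16n)\rceil,\quad\alpha=\frac{\xi}{16(\tau+1)},\quad\zeta=\frac1{4r_0\tau}.\]
Move the vertices of $H$-degree above $\Delta$, at most $\xi|N|/4$ of them, to $X$. While more than $\xi|N|/4$ vertices remain, perform the following pass.

Let $\mL'$ be the unweighted Laplacian of the remaining part of $H$, and let $\mP=\mI-\mL'/(2\Delta)$. A $\tau$-step $\mP$-walk from a uniform vertex meets $X_0$ with probability at most $1/4$. So for at least half of the vertices $v$, the walk from $v$ stays in a component of $H-X_0$ with probability at least $1/2$. For every $v$, compute $p_0=\mathbf 1_v$ and $p_{i+1}=(\mP p_i-\zeta)_+$. These vectors have support at most $1/\zeta$, and $p_\tau\ge\mP^\tau\mathbf 1_v-\tau\zeta$. For the good half of the vertices, $\|p_\tau\|_1\ge1/4$ and so $\|p_\tau\|_2^2\ge1/(16n)$. Hence some $i<\tau$ has
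\[p_i^T\mP p_i\ge\|p_{i+1}\|_2^2\ge(1-\ln(16n)/\tau)\|p_i\|_2^2.\]
By Cheeger's inequality, some nonempty set $Q_v=\{p_i>s\}$, $s\ge0$, has at most $2\Delta\sqrt{\ln(16n)/\tau}\,|Q_v|\le\xi|Q_v|/2$ boundary edges. We find it by trying all $i$ and all level sets.

Choose a maximal disjoint family of the sets found. Move their outside neighbors to $X$, and remove what is left of each set as a cluster. Since $\mP$ is doubly stochastic, each vertex lies in at most $\tau/\zeta$ sets $Q_v$. So a pass removes at least a $\zeta^2/(2\tau)$ fraction of the vertices, and there are $O(\lambda\tau/\zeta^2)$ passes. Together they add at most $\xi|N|/2$ vertices to $X$. Finally, add the remaining vertices to $X$.
\end{proof}

\section{A Fully Dynamic Algorithm: Proof of Theorem~\ref{thm:main}}
Take $\gamma$ from Lemma~\ref{lem:screen}, let $q=\Theta(\gamma\lambda^{10})$ be sufficiently large, and set
\[\beta=\frac1{100\lambda},\quad D=\Bigl\lceil\frac{4(\Lambda+1)\gamma q}\beta\Bigr\rceil,\quad d=\lambda D,\quad\eta=\frac1{100\Lambda\gamma d^2},\quad m=m(d,\eta).\]
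None of these parameters depends on the width of the hierarchy. We assume for now that the width is $\poly$, and verify this in Section~\ref{sec:batch}.

\subsection{Representatives and Witnesses}
\paragraph{Data Structure.}
A \emph{state} is a hierarchy in which every level, except possibly the last, is \emph{sealed} in the sense described below. Let $F$ be the unsealed level, or $F=\emptyset$ if there is none. A state with top $N$ and accuracy $\delta$ is \emph{tidy} if
\begin{itemize}
\item at most $d|N|$ pairs $a,b\in N$ have $c_N(a,b)\ge\delta$, and
\item each $x\in F$ has $c_N(x,u)\ge\delta$ for at most $d$ vertices $u\in N$.
\end{itemize}

\paragraph{Sealing a Level.}
To seal $F$ in a tidy state, first save the current hierarchy. For each $x\in F$, compute a nonnegative approximation $\tilde z_x$ of its profile, with error $O^*(\delta)$ and at most $d$ nonzero entries. Call $x,y$ \emph{twins} if $|\tilde z_x-\tilde z_y|\le\eta\min(\tilde z_x,\tilde z_y)+\delta^+$. For distinct $a,b\in N$, list the vertices $x$ with $\tilde z_x(a)\tilde z_x(b)\ge\delta^+$ in decreasing order of this product. By Fact~\ref{fact}(4), at most $d|N|$ lists are nonempty. Then proceed as follows.
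\begin{enumerate}
\item While some list has twins $x,y$ within $m$ positions of each other, remove both from all lists. The vertex $y$ \emph{survives}. It is the \emph{representative} of $x$, and the \emph{witnesses} of $x$ are $x$ and $y$.
\item The first $m$ vertices of each remaining list survive.
\item Every other $x\in F$ has as witnesses itself and its $m$ immediate predecessors in each of its lists. Its representative is a vertex of $N$ that maximizes $\tilde z_x$. If $\tilde z_x=0$, it has no representative.
\end{enumerate}
Each vertex is in at most $d^2$ lists, and a removal creates at most $m$ new pairs to test per list. So this takes time $|F|\cdot\poly$. There are at most $|F|/2+md|N|$ survivors, and each vertex is a witness of at most $md^2+1$ vertices. We store the witness relation in both directions. The level counts as sealed once all survivors have been promoted. From then on, the representative of a vertex of $F_j$ lies in $N_{j+1}$.

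\paragraph{Pools.}
Consider a hierarchy with top $X$. We say that $t$ \emph{touches} a vertex $y$ of its last level if the cluster of $y$ meets $\lab(t)$. If it does not, then $t\ne y$, and the formula in the proof of Lemma~\ref{lem:label} gives
\begin{equation}\label{eq:touch}
g_X(t,y)=O^*(\delta).
\end{equation}
For a witness, touching always refers to the hierarchy saved at the sealing. Let $\pool(t)$ consist of all vertices with a witness that $t$ touches, together with the vertices of the unsealed level that $t$ touches in the current hierarchy. This set is computed in time $\poly$ from at most $\Lambda+1$ labels. Put $\pool(T)=\bigcup_{t\in T}\pool(t)$. Every state will satisfy the following invariant.
\begin{itemize}
\item[$(\star)$] If $x$ is currently in a sealed level, then no endpoint of an edge updated since the sealing of that level touches a witness of $x$.
\end{itemize}
The \emph{chain} of $x$ starts at $x$ and passes to the representative for as long as the current vertex is in a sealed level and has one. It has at most $\Lambda+1$ vertices.

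\begin{lemma}\label{lem:chain}
Let $x\in V$, and let $u,v$ be distinct vertices of a set $T$. The chain of $x$ contains a vertex $y$ that lies in $\pool(T)$ or in no sealed level, and that satisfies
\[c_T(u,v\mid y)\ge c_T(u,v\mid x)-\frac{c_T(u,v)}{12\gamma}-O^*(\delta),\]
provided that the right-hand side is positive.
\end{lemma}
\begin{proof}
Follow the chain until it reaches $\pool(T)$ or leaves the sealed levels. Consider one step, from a vertex $x'\notin\pool(T)$ of a sealed level. Let $X$ and $\delta_1$ be the top and accuracy of the hierarchy saved for that level. The promotion of the survivors will ensure $\delta\ge\delta_1^+$. Let $X'$ consist of $X$, $T$, and all endpoints of edges updated since the sealing.

By $(\star)$, no vertex of $X'$ touches a witness of $x'$. So the witnesses lie outside $X'$. By~\eqref{eq:touch}, in the old graph the walk from a witness meets $X'\setminus X$ before $X$ with probability $O^*(\delta_1)$. Its profile with respect to $X'$ is therefore within $O^*(\delta_1)$ of its stored vector $\tilde z$, extended by zeros. All updated edges have both ends in $X'$, so this profile is the same in the current graph. We now use the current graph and profiles with respect to $X'$.

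If $x'$ was paired with a twin, condition (a) of Lemma~\ref{lem:replace} holds with $\theta=2\delta_1^+$. Otherwise, consider a list $a,b$ containing $x'$, and suppose that $z_{x'}(a)z_{x'}(b)>2\eta c_{X'}(a,b)$. Then its $m$ predecessors have products at least $\eta c_{X'}(a,b)$, and $c_{X'}(a,b)\ge\delta_1^+/2$. By Lemma~\ref{lem:pack} with $\theta=O^*(\delta_1)$, two of them are twins. This contradicts the termination of step~1. For pairs whose list does not contain $x'$, we have $z_{x'}(a)z_{x'}(b)\le2\delta_1^+$. So condition (b) holds with $2\eta$ and $\theta=2\delta_1^+$, unless $\tilde z_{x'}=0$. In that last case $c_T(u,v\mid x')=O^*(\delta)$.

Each step thus loses at most $8\eta d^2c_T(u,v)+O^*(\delta)$, and $8\Lambda\eta d^2<1/(12\gamma)$. If the right-hand side in the lemma is positive, we cannot get stuck at a vertex without a representative.
\end{proof}

\subsection{Computing Screening Sets}
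Fix a state with top $N$ and accuracy $\delta$. Labels, pools, chains and tameness refer to this state. Put $\theta_0=\delta$ and $\theta_i=\theta_{i-1}^+$.

\begin{lemma}\label{lem:close}
For $0\le i\le\lambda$ there is a procedure $\textsc{Close}_i(B)$ that takes a set with $|B|\le2^i$ and returns a $(d,\theta_i)$-tame set $A\supseteq B$ with $|A|\le(1+2\beta)^i|B|\le1.03|B|$. It runs in time $|B|\cdot\poly$.
\end{lemma}

We prove this by induction on $i$, using the following subroutine.

\begin{lemma}\label{lem:greedy}
Suppose that $\textsc{Close}_{i-1}$ is available. Let $A$ be $(\poly,\theta_{i-1})$-tame, let $B\subseteq N\cup A$ with $\beta|B|\le2^{i-1}$, and let $Z\subseteq V$. There is a procedure $\textsc{Screen}_i(A,B,Z)$ that returns a set $X$ with $|X|\le\beta|B|$ such that each $a\in Z\setminus X$ has $c_{N\cup A\cup X}(a,u)\ge\theta_i$ for at most $D$ vertices $u\in B$.

The set $X$ is the union of the outputs of at most $q$ calls to $\textsc{Close}_{i-1}$, whose inputs have total size at most $\beta|B|$. If $Z\cap(N\cup A)=\emptyset$, the remaining time is $(|A|+|B|+|Z|)\cdot\poly$. Otherwise we also spend $\poly$ time per vertex of $F$ and per stored entry of the top matrix.
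\end{lemma}
\begin{proof}
A \emph{request} is a pair of distinct vertices $(a,u)\in Z\times B$. Start with $X=\emptyset$ and repeat the following pass until no request is left.
\begin{enumerate}
\item Promote $A\cup X$ in a temporary version of the fixed state. Its top is $N'=N\cup A\cup X$, and its accuracy is $O^*(\theta_{i-1})$.
\item Compute the values $c_{N'}(a,u)$ from Lemma~\ref{lem:label} or from the top matrix. Discard for good every request whose computed value is below $\theta_i/2$. Then discard all requests of $a$ if $a\in X$ or if at most $D$ of them are left. (Requests with computed value zero are never listed.)
\item For each remaining request $(a,u)$, list vertices that \emph{cover} it. These are $a$ itself and every candidate $y$, as specified below, whose computed ratio $c_{N'}(a,u\mid y)/c_{N'}(a,u)$ is at least $1/(4\gamma)$.
\item Run the greedy maximum coverage algorithm to choose a set $Y$ of at most $k_0=\lfloor2(\Lambda+1)\gamma|B|/D\rfloor$ vertices. Add $\textsc{Close}_{i-1}(Y)$ to $X$.
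\end{enumerate}
If $a\notin N'$, let $T_a$ consist of $a$ and the support of the computed vector $c_{N'}(a,\cdot)$. The candidates are the $\poly$ vertices of $\pool(T_a)\setminus N'$, and we test each of them by Lemma~\ref{lem:label}. If $a\in N'$, let $T_a=N'$. The candidates are the vertices of $(\pool(N')\cup F)\setminus N'$. For each of them we compute its sparse profile once, and read off the covered requests by Fact~\ref{fact}(4). So a pass takes the stated time.

\emph{Some $k_0$ vertices cover half of the remaining requests.} Let $X^*$ be the set given by Lemma~\ref{lem:screen} for $B$ and $D/2$. The chains of its members contain at most $k_0$ vertices. They cover all requests of every $a\in X^*$. For $a\notin X^*$, at least half of its remaining requests have $c_{X^*}(a,u)<\delta_0$. Fix such a request and put $c=c_{N'}(a,u)\ge\theta_i/3$.

Classify the walks summed in $c$ by their first interior vertex in $X^*$. Those without such a vertex weigh less than $\delta_0$. Those for which it is $x$ weigh at most $c_{X^*}(a,x)$, and this is below $\delta_0$ for all but $\gamma$ vertices $x$. Hence some $x\in X^*$ has $c_{N'}(a,u\mid x)\ge c/(2\gamma)$.

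Replacing $N'$ by $T_a$ adds walks of total weight at most $\sum_{b\in N'\setminus T_a}c_{N'}(a,b)=O^*(\theta_{i-1})$. So Lemma~\ref{lem:chain} with $T=T_a$ gives a vertex $y$ in the chain of $x$ with $c_{N'}(a,u\mid y)\ge c/(3\gamma)$. In particular $y\notin N'$, and so $y\in\pool(T_a)\cup F$. If $a\notin N'$ and $y\in F$, then $g_N(a,y)\ge c_{N'}(a,u\mid y)/\Gamma^2$, so $a$ touches $y$ by~\eqref{eq:touch}. In all cases $y$ is a candidate, and it covers $(a,u)$.

\emph{The number of passes.} The greedy choice covers at least a $(1-1/e)/2\ge1/4$ fraction of the requests. A covered request is either discarded in the next pass, or its true value shrinks by a factor $1-1/(5\gamma)$. So no request is covered more than $q_0=O(\gamma\lambda^9)$ times. Give each request $q_0$ tokens, and take one away whenever it is covered. The number of tokens held by remaining requests shrinks by a factor $1-1/(4q_0)$ per pass. Hence there are $O(q_0\lambda)\le q$ passes, and $|X|\le1.03\,qk_0\le\beta|B|$.
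\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
If $|B|\le1$, return $B$. Otherwise apply $\textsc{Close}_{i-1}$ to the two halves of $B$, and let $A_0=B_0$ be the union of the results. For $j=0,1,\dots$ compute
\begin{equation}\label{eq:gen}
B_{j+1}=\textsc{Screen}_i(A_j,B_j,Z_j),\qquad A_{j+1}=A_j\cup B_{j+1},
\end{equation}
where $Z_j=\lab(B_j)\setminus(N\cup A_j)$. Stop when $B_j$ is empty, which happens within $\lambda$ iterations, and return the last set $A=A_j$. Each $A_j$ is a union of at most $2+\lambda q$ outputs of $\textsc{Close}_{i-1}$, so Lemma~\ref{lem:greedy} applies. Also $|A|\le(1+2\beta)|B_0|$.

To check tameness, let $a\in F_l\setminus A$ and $u\in B_j\setminus N_l$ satisfy $c_{N_l\cup A}(a,u)\ge\theta_i$. By~\eqref{eq:label}, $a\in Z_j$. By monotonicity, $c_{N\cup A_{j+1}}(a,u)\ge\theta_i$. So there are at most $D$ such $u$ for each $j$, and at most $\lambda D=d$ in total.

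The recursive calls have total input size at most $(1+2\beta)|B|$, and the other work takes time $|B|\cdot\poly$. The time per input vertex thus satisfies $t_i\le(1+2\beta)t_{i-1}+\poly$, which gives $t_\lambda=\poly$.
\end{proof}

We write $\textsc{Close}$ for $\textsc{Close}_\lambda$. The same loop restores sparsity at the top.

\begin{lemma}\label{lem:tidy}
A state can be made tidy by promoting a $(d,\theta_\lambda)$-tame set of size at most $2\beta|N|$. This takes $\poly$ time per vertex of $F$ and per stored entry of the top matrix.
\end{lemma}
\begin{proof}
Run~\eqref{eq:gen} with $i=\lambda$, $A_0=\emptyset$, $B_0=N$ and $Z_j=\lab(B_j)\cup F\cup N\cup A_j$. As before, the resulting set $A$ is tame and $|A|\le2\beta|N|$. Promote it, and declare the new accuracy to be $\theta_\lambda^+$. The new top is $N'=\bigcup_jB_j$.

Call a pair \emph{large} if its $c_{N'}$-value is at least $\theta_\lambda$. Each $x\in F\setminus A$ forms a large pair with at most $D$ vertices of each $B_j$, hence with at most $d$ vertices of $N'$. For a large pair inside $N'$, let $j$ be the last index such that $B_j$ contains one of its vertices, say $u$. The other vertex $a$ lies in $Z_j\setminus B_{j+1}$. Charge the pair to $a$. Each vertex is charged at most $D$ times per index, so there are at most $d|N'|$ large pairs.
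\end{proof}

\subsection{Processing Batches of Updates}\label{sec:batch}
\paragraph{Shrinking the Top.}
A \emph{round} starts from a state with top $N$ in which all levels are sealed. It has four steps.
\begin{enumerate}
\item Make the state tidy by Lemma~\ref{lem:tidy}.
\item Append a level by Lemma~\ref{lem:elim} with $\xi=1/(100md)$.
\item Make the state tidy again.
\item Compute the representatives and witnesses of the new level. Apply $\textsc{Close}$ to the survivors and promote the result, which seals the level.
\end{enumerate}
The new level has at most $1.02|N|$ vertices, and the top after step~3 has at most $0.011|N|/(md)$. So there are at most $0.53|N|$ survivors, and the final top has at most $2|N|/3$ vertices. After at most $2\lambda$ rounds the top is empty. A round writes $|N|\cdot\poly$ entries into the top matrix. Hence all these rounds together take $\poly$ time per vertex and per stored entry of the initial top.

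\paragraph{Preprocessing.}
Start with no levels, top $V$, the matrix $\mM$ and accuracy $\delta_0$. Run rounds until the top is empty. A $K_h$-minor-free graph has $O(h^2n)$ edges, so this takes time $n\cdot\poly$.

\paragraph{Handling Edge Insertions/Deletions.}
Suppose that the top is empty and that we receive a batch of $b$ updates with endpoint set $U$. Promote $\textsc{Close}(U\cup\pool(U))$, and then add the change of $\mM$ to the top matrix. This change is supported on $U\times U$. It therefore adds the same matrix to every $\mS_{N_j}$ and leaves the rows of all clusters unchanged. Invariant $(\star)$ is preserved, because $\pool(U)$ has left the sealed levels. Finally, run rounds until the top is empty. The worst-case time for the batch is $b\cdot\poly$.

We apply at most $\lambda$ batches in succession after a preprocessing, and we now check the standing assumptions. There are at most $2\lambda(\lambda+1)=\Lambda$ rounds, and so at most $\Lambda$ levels. Each round or batch replaces $\delta$ by $\delta^+$ at most $O(\lambda)$ times, so all accuracies and thresholds stay below $2^{O(\lambda^7)}\delta_0\le2^{-\lambda^8}$. Each level is created with width $(hmd\lambda)^{O(1)}=\poly$, and each of the $O(\Lambda)$ permanent promotions adds at most $d$ to it. So the width is always $\poly$.

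\paragraph{Handling Queries.}
When the top is empty, $g_N=\mM^{-1}$. For $s\ne t$, Lemma~\ref{lem:label} gives
\[\psi=\omega\,\chi_{s,t}^T\mM^{-1}\chi_{s,t}=\chi_{s,t}^T(\mL+\mI/\omega)^{-1}\chi_{s,t}\]
with error at most $2^{-\lambda^7}$, in time $\poly$. The positive eigenvalues of $\mL$ are at least $1/n^2$. So if $s$ and $t$ are connected, then
\[\frac{\energy_G(s,t)}{1+\eps/8}\le\psi\le\energy_G(s,t),\qquad\frac1{nW}\le\energy_G(s,t)<n.\]
Otherwise the projection of $\chi_{s,t}$ onto the kernel of $\mL$ gives $\psi\ge2\omega/n\ge16n$. We return $\infty$ if the computed value exceeds $2n$, and $1+\eps/2$ times this value otherwise.

\subsection{From Batches to Worst-Case Update Time}
Let $k=\lceil\log_2n\rceil\le\lambda$. For $0\le i\le k$ and each multiple $\tau$ of $2^i$, we build a state $\Sigma(i,\tau)$ with empty top for the graph after $\tau$ updates. All states $\Sigma(i,0)$ are the result of the initial preprocessing. For $\tau>0$ there are two cases.
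\begin{itemize}
\item $\Sigma(k,\tau)$ is obtained by preprocessing a snapshot of the graph.
\item For $i<k$, let $\tau'$ be the largest nonnegative multiple of $2^{i+1}$ with $\tau'+2^{i+1}\le\tau$, or $0$ if there is none. We obtain $\Sigma(i,\tau)$ from $\Sigma(i+1,\tau')$ by applying the updates $\tau'+1,\dots,\tau$ as one batch. This batch has size less than $2^{i+2}$.
\end{itemize}
In both cases the work is $2^i\cdot\poly$, and we spread it evenly over the updates $\tau,\dots,\tau+2^i-1$. Thus $\Sigma(i+1,\tau')$ is complete before it is needed. By persistence, building one state never alters another. Every state results from at most $k$ batches after a preprocessing, as Section~\ref{sec:batch} requires.

At any time, at most one construction is in progress for each $i$. So every update takes $\poly$ time in the worst case. The state $\Sigma(0,\tau)$ is finished during update $\tau$, and it answers all queries until the next update. The states derived from one preprocessing are built and used during $O(n)$ updates, after which their memory is reused. The space is therefore $n\cdot\poly$. Since $\poly=(h\log(nW/\eps))^{O(1)}$, this proves Theorem~\ref{thm:main}. \qed

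\end{document}
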